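\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}[1]{{}^t\!#1}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\lt}{\mathsf{l}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sat}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
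\newcommand{\W}{\mathcal{W}}
\newcommand{\dm}{d^\times\!}

\begin{document}
\title{Lattice models and the Jacquet--Mao fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the fundamental lemma of Jacquet and Mao for the full spherical Hecke algebra of $\GL_r$, for every $r$ and every nonarchimedean local field $F$ of odd residue characteristic. It equates Kloosterman integrals on symmetric matrices with Kloosterman integrals on the metaplectic double cover. More generally, we find the transfer of \emph{every} spherical function on symmetric matrices, extending formulas of Sali\'e and Kohnen to all ranks. Both kinds of integrals serve as boundary conditions for one lattice model with spins in $F^\times$. We identify the resulting partition functions using R-matrices, one relation for each simple reflection, and a ground state.
\end{abstract}
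\maketitle
\tableofcontents

\section{Introduction}

Many special functions of $p$-adic representation theory are partition functions of lattice models. Brubaker, Buciumas, Bump and Gustafsson \cite{BBBG} showed this for all values of the Iwahori and parahoric Whittaker functions of $\GL_r$. Their method has three ingredients. The rows of the model are assembled from elementary vertices. Intertwining integrals act on partition functions as R-matrices. Finally, two quantities of different origin are proved equal because they obey the same relation for each simple reflection and agree on a ground state. Here we treat a problem about orbital integrals, organizing part of the argument along the lines of the last two ingredients.

Jacquet \cite{J1,J2} proposed to compare orthogonal periods on $\GL_r$ with Whittaker coefficients on its double cover by a relative trace formula, which Mao \cite{Mao} wrote down for all $r$. At the unramified places the comparison calls for an identity of Kloosterman integrals for each element of the spherical Hecke algebra. This is the \emph{Jacquet--Mao fundamental lemma}.

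Let us state it. Let $F$ be a nonarchimedean local field with integers $\oo$, maximal ideal $\pp=\varpi\oo$ and residue field of odd order $q$. Let $\psi$ be an additive character of conductor $\oo$, let $(\ ,\ )$ be the quadratic Hilbert symbol, and let $\gamma$ be the Weil index. Put $G=\GL_r(F)$ and $K=\GL_r(\oo)$. Let $T$ be the diagonal torus and $N,N^-$ the upper and lower unipotent groups. Write $\psi(n)=\psi(\tp n)=\psi(\sum n_{i,i+1})$ for $n\in N$. Let $X$ be the space of invertible symmetric matrices, and let $\tG$ be the double cover of $G$, with its standard section $\s$ over $T$. For $a\in T$ put
\[
\delta(a)=\prod_{i<j}|a_i/a_j|,\qquad \omega(a)=\prod_{i}\gamma(a_i)^{r-i}.
\]
For $\Phi\in C_c^\infty(X)$ and genuine $f\in C_c^\infty(\tG)$ define
\begin{align*}
I(a,\Phi)&=\omega(a)\,\delta(a)^{1/4}\int_N\Phi(\tp n\,a\,n)\,\psi(n)^2\,dn,\\
J(a,f)&=\delta(a)^{1/2}\int_{N^-}\int_N f(\bar n\,\s(a)\,n)\,\psi(\bar n)\psi(n)\,dn\,d\bar n.
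\end{align*}
We say that $\Phi$ \emph{matches} $f$ if $I(a,\Phi)=J(a,f)$ for all $a\in T$.

The spherical Hecke algebra $\mathcal H$ of $G$ acts on $K$-invariant functions on $X$ by
\[
(\Phi*\varphi)(x)=\int_G\Phi(\tp{g^{-1}}xg^{-1})\,\varphi(g)\,dg,\qquad \operatorname{vol}K=1.
\]
Let $\varphi\mapsto\tilde\varphi$ be the Shimura homomorphism from $\mathcal H$ to the genuine spherical Hecke algebra of $\tG$, recalled in Section~\ref{sec:prelim}. Let $\Phi_0$ be the characteristic function of $X\cap K$.

\begin{maintheorem}\label{thmA}
For every $\varphi\in\mathcal H$, the function $\Phi_0*\varphi$ matches $\tilde\varphi$.
\end{maintheorem}

The conjecture is usually written on the cell $Nw_0TN$. Since $w_0\in K$, translation by $w_0$ passes between the two forms. For $r=2$ and the unit element it amounts to Sali\'e's formula: if $|a_1|<1=|a_1a_2|$, then
\[
\int_{\oo^\times}(b,a_1)\,\psi\Bigl(\frac b{a_1}-\frac{a_2}b\Bigr)db=\gamma(a_1)|a_1|^{1/2}\sum_{y^2=-a_1a_2}\psi\Bigl(\frac{2y}{a_1}\Bigr).
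\]

Jacquet \cite{J1} treated $r=2$ and Mao \cite{Mao} treated $r=3$. For general $r$, Do proved the case of the unit element in positive characteristic by geometric methods \cite{Do1}, and transferred it to $p$-adic fields with $p$ large \cite{Do2}. General Hecke functions are also discussed in a lecture of Do \cite{Do3}, but we know of no published proof for them. Our argument is local and needs no assumption on $p$ beyond $p\neq2$.

The functions $\Phi_0*\varphi$ form only a small part of the $K$-invariant functions on $X$. Our second result accounts for all of them.

\begin{maintheorem}\label{thmB}
Let $g_1,g_2\in\tG$. There is a unique $K$-invariant $\Phi_{g_1,g_2}\in C_c^\infty(X)$ such that, for all $\varphi\in\mathcal H$,
\[
\Phi_{g_1,g_2}*\varphi\quad\text{matches}\quad g\mapsto\tilde\varphi(g_1gg_2).
\]
We have $\Phi_{1,1}=\Phi_0$. The functions $\Phi_{g_1,g_2}$ and their products with $(\det x,\varpi)$ span the space of $K$-invariant functions in $C_c^\infty(X)$.
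\end{maintheorem}

The function $\Phi_{g_1,g_2}$ is explicit. Its Radon transform is the product \eqref{eq:E} of two metaplectic Whittaker functions, from which it is recovered by a finite triangular algorithm. For $g_1,g_2$ in the torus, Theorem~\ref{thmB} evaluates the long element metaplectic Kloosterman sums with arbitrary nondegenerate characters. For $r=2$ this is a local form of Kohnen's identity with genus characters \cite{Koh}.

For Hermitian matrices, the analogue of Theorem~\ref{thmA} is due to Jacquet \cite{J3} and that of Theorem~\ref{thmB} to Offen \cite{Off2}; see also Mao and Wan \cite{MW}. In that setting both sides sit in vector spaces and have Fourier transforms. The group $\tG$ has no such embedding, and the lattice model takes its place.

It would be interesting to have a version of these results for the Chevalley involution of any split simply laced group. Much of our argument is a reduction to rank one, but Section~\ref{sec:model} is specific to $\GL_r$. We consider only the regular orbits, and we make no global claims.

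\section{Outline of the paper}

A state of our model is a triangular array of elements of $F^\times$, shaped like a Gelfand--Tsetlin pattern. Its Boltzmann weight is a product of local factors, each made of a Hilbert symbol and a value of $\psi$. Without the Hilbert symbols this is the $p$-adic form of Givental's integral \cite{Giv}, or of the geometric crystal of Berenstein and Kazhdan \cite{BK}. We weight the top row by a Kloosterman integral.

After the preliminaries in Section~\ref{sec:prelim}, we show in Section~\ref{sec:model} that removing a row has a meaning on each side of the comparison. In Section~\ref{sec:R} we deduce that the partition function equals two transforms $Z(\Phi)$ and $Z(f)$ defined through the principal series. In Section~\ref{sec:spherical} we compute these for spherical data and find that they agree. In Section~\ref{sec:FL} the Plancherel formula recovers the Kloosterman integrals from them. Table~\ref{tab} gives the dictionary.

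\begin{table}[htb]
\caption{Two readings of the lattice model.}\label{tab}
\small
\begin{tabular}{lll}
\toprule
Lattice model & Symmetric matrices & Double cover\\
\midrule
top boundary & $I(\Phi)$ & $J(f)$\\
row transfer matrix & Fourier transform & constant term\\
R-matrix & equation for Radon transforms & equation for Whittaker functions\\
ground state & elementary divisors & contribution of $N^-(\oo)$\\
\bottomrule
\end{tabular}
\end{table}

Several steps have antecedents. Lemma~\ref{lem:gauss} is a version of Sato's functional equation \cite{Sato} and of the inversion formula of Jacquet and Offen \cite{J3,Off1}. Its use to remove a row is modeled on the archimedean recursions of Stade and Ishii \cite{Sta,IS}. Spherical functions on $X$ were studied by Hironaka \cite{Hir}, and the link with products of two metaplectic Whittaker functions is suggested by Chinta and Offen \cite{CO1,CO2}. Our handling of regularized integrals and of the Plancherel formula follows ideas of Lapid and Mao \cite{LM} and of Sakellaridis and Venkatesh \cite{SV}.

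\section{Kloosterman integrals and Radon transforms}\label{sec:prelim}

Let $v$ be the valuation. We give $\oo$ volume $1$, put $\dm c=dc/|c|$, and use product measures on $N$, $N^-$, $T$ and on the space $V$ of all symmetric matrices. As a limit over large balls, $\int_F\psi(cx^2)\,dx=\gamma(c)|c|^{-1/2}$. We have $\gamma(c)=1$ if $v(c)$ is even, and
\[
\gamma(cc')=\gamma(c)\gamma(c')(c,c'),\qquad \gamma(-c)=\gamma(c)^{-1}=(c,-1)\gamma(c).
\]
If $x\in X$ is equivalent to $b\in T$, then $\gamma(x)=\prod\gamma(b_k)$ and $\epsilon(x)=\prod_{j\le k}(b_j,b_k)$ depend only on $x$.

Let $d_k$ be the $k$-th leading principal minor, let $\alpha_i(t)=t_i/t_{i+1}$, and let $B=TN$ and $B^-=TN^-$. The group $G$ acts by $(g\Phi)(x)=\Phi(\tp gxg)$. On $x=\tp nan$ and $g=\bar nan$ the invariant measures are
\[
|\det x|^{-(r+1)/2}dx=\delta(a)^{1/2}\,\dm a\,dn,\qquad dg=\delta(a)\,d\bar n\,\dm a\,dn.
\]
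Inner products refer to these measures. A subscript indicates the size of the matrices when it is not $r$.

We use the cover of Kazhdan and Patterson \cite{KP} with the cocycle of \cite{BLS}, through the following facts. Unipotent subgroups lift canonically, compatibly with conjugation. Let $u_i(c)$ and $\bar u_i(c)$ be the lifted simple root elements. Put $w_i(c)=u_i(c)\bar u_i(-1/c)u_i(c)$ and $w_i=w_i(1)$. The coordinate cocharacters lift to homomorphisms $e_i:F^\times\to\tT$ with
\[
e_i(c)e_j(c')=(c,c')\,e_j(c')e_i(c)\quad(i\ne j),\qquad \s(t)=e_r(t_r)\cdots e_1(t_1).
\]
Put $h_{kl}(c)=e_k(c)e_l(c)^{-1}$ and $h_i=h_{i,i+1}$. Then $w_i(c)=h_i(c)w_i$. The group $K$ lifts so as to contain $u_i(\oo)$, $\bar u_i(\oo)$ and $e_i(\oo^\times)$, and $\tG_{r-1}$ is the upper left block of $\tG$. For $\tau\in\tT$ and $\kappa=\alpha_i(\tau)^{-1}$ these relations give
\begin{equation}\label{eq:conj}
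h_i(c)\tau=(c,\kappa)\,\tau h_i(c),\qquad w_i^{-1}\tau w_i=(\kappa,-1)\,\tau h_i(\kappa).
\end{equation}
In particular $w_i^{-1}e_{i+1}(c)w_i=e_i(c)$ and $w_i^{-1}e_i(c)w_i=(c,-1)e_{i+1}(c)$. We fix
\[
w=w_{r-1}\cdots w_1,\qquad w_0=w_1(w_2w_1)\cdots(w_{r-1}\cdots w_1).
\]

Let $\E$ be the space of genuine integrable functions on $\tT$ that are invariant under an open subgroup of $T(\oo)^2$. Such functions are bounded, hence square integrable. Put $\rr(\tau')H(\tau)=H(\tau\tau')$ and $\lt(\tau')H(\tau)=H(\tau'\tau)$. The operators $z_k=\rr(e_k(\varpi^2))$ commute with all translations. Let $\one\in\E$ be equal to $1$ on $T(\oo)$ and supported on its preimage.

On either group the Satake transform is $\Sat f(\tau)=\delta(\tau)^{-1/2}\int_Nf(u\tau)\,du$. For $\varphi\in\mathcal H$ put $\hat\varphi=\sum_\lambda\Sat\varphi(\varpi^\lambda)z^{-\lambda}$. By the metaplectic Satake isomorphism there is a unique genuine $K$-biinvariant $\tilde\varphi$ with $\Sat\tilde\varphi=\hat\varphi\,\one$. This gives all such functions supported where $v(\det)$ is even.

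We need Macdonald's formula on both groups. For dominant $\lambda$, the biinvariant functions supported on $K\varpi^\lambda K$ and on $\pm K\s(\varpi^{2\lambda})K$ both have as Satake transform a multiple of the Hall--Littlewood polynomial $P_\lambda(z^{-1};q^{-1})$. See \cite{Mac} for $G$ and \cite{CO2} for $\tG$; compare \cite{Sav} and \cite[Appendix A]{PP}. Hence $\tilde\varphi(1)=\varphi(1)$, and the two groups have the same inversion formula:
\begin{equation}\label{eq:planch}
\varphi(1)=\sum_\lambda\mu_\lambda\,\Sat\varphi(\varpi^\lambda),\qquad f(1)=\sum_\lambda\mu_\lambda\,\Sat f(\s(\varpi^{2\lambda})).
\end{equation}
Here $f$ is any genuine spherical function of compact support, and $\mu=\sum\mu_\lambda z^\lambda$ is the absolutely convergent Fourier series of a positive multiple of $\prod_{k\ne l}(1-z_k/z_l)/(1-q^{-1}z_k/z_l)$.

Let $N_m=\{n\in N: n_{ij}\in\pp^{-m(j-i)}\}$ and $N_m^-=\tp N_m$. Define
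\[
\Phi^{(m)}=\int_{N_m}\psi(n)^2\,n\Phi\,dn,\qquad f^{(m)}(g)=\int_{N_m^-\times N_m}f(\bar ngn)\psi(\bar n)\psi(n)\,d\bar n\,dn.
\]
The next lemma is standard \cite{CS}. It holds equally for $N^-$ and for products of two groups.

\begin{lemma}\label{lem:stable}
Let $P\supset T$ be a parabolic subgroup with $P\dot wN$ open, and let $\chi$ be a nondegenerate character of $N$. Let $\phi$ lie in a representation of $G$ or $\tG$ smoothly induced from the Levi subgroup of $P$. For large $m$, the function $\int_{N_m}\chi(n)\phi(\,\cdot\,n)\,dn$ is supported over $P\dot wN_m$. If $P$ is a Borel subgroup, its value at $\dot w$ is independent of large $m$.
\end{lemma}

\begin{proof}
If $PxN$ is not open, with $x$ in the Weyl group, then $x$ conjugates some simple root subgroup into the unipotent radical of $P$. So the sections over this double coset have no twisted coinvariants. Hence some average of $\phi$ vanishes off the open coset. Its support is compact modulo $P$, so lies in some $P\dot wN_m$, and the assertions follow.
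\end{proof}

Let $t^*=\operatorname{diag}(t_r,\dots,t_1)$. The \emph{Radon transform} of $\Phi$ is the genuine function
\[
\A\Phi(\s(t))=\omega(t)\,\delta(t)^{1/4}\int_N\Phi(n\,t^*\,\tp n)\,dn.
\]
For $\bar n\in N^-$ and $t\in T$, a change of variables gives
\begin{equation}\label{eq:Aequiv}
\A(\bar nt\,\Phi)=\delta(t)^{-1/2}\,\rr(\s(t^{*2}))\,\A\Phi.
\end{equation}
So $g\mapsto\A(g\Phi)$ lies in a representation induced from $B^-$. For $K$-invariant $\Phi$, the Iwasawa decomposition then gives
\begin{equation}\label{eq:hecke}
\A(\Phi*\varphi)=\hat\varphi\,\A\Phi.
\end{equation}

\begin{lemma}\label{lem:L1}
The function $\prod_{k<r}|d_k|^{-1/2}$ is locally integrable on $V$. For $\Phi\in C_c^\infty(X)$ we have $\A\Phi\in\E$ and $I(\Phi)\in L^1(T)$. If $\Phi,\Phi'$ are $K$-invariant, then $\langle\Phi,\Phi'\rangle=\langle\mu\A\Phi,\A\Phi'\rangle$.
\end{lemma}

\begin{proof}
Let $\Phi,\Phi'$ be $K$-invariant and $M(g)=\langle g\Phi,\Phi'\rangle$. If $M(\varpi^\lambda)\neq0$ then $\sum\lambda_i$ is bounded. Both $x_{ij}$ and $\varpi^{\lambda_i+\lambda_j}x_{ij}$ are bounded on the domain of integration, so
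\[
|M(\varpi^\lambda)|\le C\,q^{-\frac12\sum_{i\le j}|\lambda_i+\lambda_j|}.
\]
The kernel $|x+y|-|x-y|=2\operatorname{sgn}(xy)\min(|x|,|y|)$ on $\mathbb R$ is positive semidefinite. Therefore
\[
\sum_{i\le j}|\lambda_i+\lambda_j|\ge\sum_{i<j}|\lambda_i-\lambda_j|+\sum_i|\lambda_i|.
\]
By Macdonald's formula, $\sum_\nu\Sat 1_{K\varpi^\lambda K}(\varpi^\nu)$ is at most $q^{\frac12\sum_{i<j}|\lambda_i-\lambda_j|}$ times a factor of polynomial growth. Hence $\sum_\nu\Sat|M|(\varpi^\nu)<\infty$, and \eqref{eq:planch} applies to $M$ by dominated convergence.

Computing the Satake transform along $N^-$ and writing $x=nt^*\tp n$, we find
\[
\Sat M(\varpi^\nu)=\langle z^\nu\A\Phi,\A\Phi'\rangle.
\]
Take $\Phi=\Phi'\ge0$ and sum over $\nu$. The result is a positive multiple of $\sum_C(\int_C|\A\Phi|)^2$, where $C$ runs over the finite set $T/T^2$. So $\A\Phi$ is integrable. The formula for $\langle\Phi,\Phi'\rangle=M(1)$ now follows from \eqref{eq:planch}.

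Reversing the order of the basis, integrability of $\A\Phi$ for all $\Phi\ge0$ says that $\prod_{k<r}|d_k|^{-1/2}$ is locally integrable on $X$. This gives $I(\Phi)\in L^1$. For $V$, apply the statement in size $2r$ to the compact open set of matrices $\left(\begin{smallmatrix}x&b\\ \tp b&c\end{smallmatrix}\right)$ with $x\in V(\oo)$, $b\in K$ and $c\in\varpi V(\oo)$, and rescale.
\end{proof}

\section{The lattice model}\label{sec:model}

A \emph{state} is a sequence of rows $a^{(k)}\in T_k$, for $k=r,\dots,1$. Two consecutive rows $a\in T_r$ and $b\in T_{r-1}$ have Boltzmann weight
\[
Q(a,b)=\operatorname{sgn}(a,b)\prod_{k=1}^{r-1}\psi\Bigl(\frac{a_{k+1}}{b_k}-\frac{b_k}{a_k}\Bigr),\qquad
\operatorname{sgn}(a,b)=\prod_{k=1}^{r-1}\bigl(d_k(a)d_k(b),\,b_k\bigr).
\]
The \emph{row transfer matrix} is the operator $Q\Omega(b)=\int_TQ(a,b)\Omega(a)\,\dm a$ on integrable functions. Throughout this section $r\ge2$.

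We begin with symmetric matrices. For $\Psi\in C_c^\infty(V)$ put $\hat\Psi(y)=\int_V\Psi(x)\psi(\operatorname{tr}xy)\,dx$.

\begin{lemma}\label{lem:gauss}
Let $\varepsilon\in\{0,1\}$ and $\xi=\operatorname{diag}(\xi_1,\dots,\xi_r)$ with $\xi_2\cdots\xi_r\ne0$. Writing $x=\tp nan$, we have
\[
\int_N\hat\Psi(u\,\xi\,\tp u)\psi(u)^{-2\varepsilon}du
=\int_V\Psi(x)\,\psi(n)^{2\varepsilon}\,\psi\Bigl(\sum_ia_i\xi_i-\sum_{i<r}\frac{\varepsilon}{a_i\xi_{i+1}}\Bigr)\prod_{i<j}\frac{\gamma(a_i\xi_j)}{|a_i\xi_j|^{1/2}}\,dx.
\]
\end{lemma}

\begin{proof}
The integrand on the left has compact support, so we may integrate over $N_m$ with $m$ large. Interchange the integrals and replace $u$ by $n^{-1}u$. The inner integral becomes
\[
\psi(n)^{2\varepsilon}\int_{nN_m}\psi\Bigl(\sum_{i\le j}a_i\xi_ju_{ij}^2\Bigr)\psi(u)^{-2\varepsilon}\,du.
\]
For fixed $x$ and large $m$ this is a product of Gaussian integrals, with the stated value.

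For every $m$, the set $nN_m$ is a translate of a lattice $L$ in the coordinates $u_{ij}$. The square of the absolute value of the integral is at most $\operatorname{vol}(L)\operatorname{vol}(L^\#)=\prod_{i<j}|a_i\xi_j|^{-1}$, where $L^\#$ is the dual lattice for the quadratic form in the exponent. Since $\prod_{i<j}|a_i|=\prod_{k<r}|d_k|$, Lemma~\ref{lem:L1} lets us pass to the limit.
\end{proof}

Let $U_1\subset N$ be the subgroup whose off-diagonal entries lie in the first row. Given $\Phi\in C_c^\infty(X)$, put $\Psi=|\det|^{-(r+3)/4}\Phi$. Define functions on $X_{r-1}$ by
\[
\PP\Phi(x)=\epsilon(x)\gamma(x)^{1-r}|\det x|^{-r/4}\,\hat\Psi(0\oplus x^{-1}),\qquad
\Phi^\flat=\int_{U_1}\psi(u)^2\,\PP(u\Phi)\,du.
\]
When $\det x$ is confined to a compact subset of $F^\times$, the last integrand is compactly supported in $(u,x)$. On such a set $\Phi^\flat$ is therefore a test function, and
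\begin{equation}\label{eq:flatX}
(\Phi^\flat)^{(m)}=\PP(\Phi^{(m)})\qquad\text{for large }m.
\end{equation}

\begin{proposition}\label{prop:rowX}
We have $I(\Phi^\flat)=Q\,I(\Phi)$.
\end{proposition}

\begin{proof}
Up to the factor $\omega(b)\delta(b)^{1/4}\epsilon(b)\gamma(b)^{1-r}|\det b|^{-r/4}$, the value $I(b,\Phi^\flat)$ is the left side of Lemma~\ref{lem:gauss} with $\varepsilon=1$ and $\xi=0\oplus b^{-1}$. On the right side, $dx=\prod|a_i|^{r-i+1}\dm a\,dn$. The absolute values of the $a_i$ combine to $\delta(a)^{1/4}$ and those of the $b_k$ cancel. Finally
\[
\prod_{i\le k<r}\gamma(a_ib_k)=\omega(a)\prod_k\gamma(b_k)^k\,(d_k(a),b_k),
\]
while $\omega(b)\prod\gamma(b_k)^k=\gamma(b)^{r-1}$ and $\epsilon(b)=\prod(d_k(b),b_k)$.
\end{proof}

We turn to the cover, where a row is obtained by fusing $r-1$ elementary factors. Let $U$ be the unipotent radical of the standard parabolic subgroup of type $(r-1,1)$. Put
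\[
g(a,b)=\bar u_{r-1}\Bigl(\frac{-a_r}{b_{r-1}}\Bigr)\cdots\bar u_1\Bigl(\frac{-a_2}{b_1}\Bigr)\;\s(a)\;u_{r-1}\Bigl(\frac{b_{r-1}}{a_{r-1}}\Bigr)\cdots u_1\Bigl(\frac{b_1}{a_1}\Bigr).
\]

\begin{lemma}\label{lem:fusion}
We have $g(a,b)\in\operatorname{sgn}(a,b)\,U\,e_r(\det a/\det b)\,\s(b)\,w$.
\end{lemma}

\begin{proof}
Since $u_i$ commutes with $\bar u_j$ for $i\ne j$, induction gives $g(a,b)=L_{r-1}\cdots L_1e_1(a_1)$ with
\[
L_k=\bar u_k(-a_{k+1}/b_k)\,e_{k+1}(a_{k+1})\,u_k(b_k)=e_{k+1}(a_{k+1})\,u_k(-b_k)\,w_k(b_k).
\]
Moving the factors $u_k(-b_k)$ to the left conjugates them into $U$. Next we use the relation $w_k(b)e_k(c)=(b,c)e_{k+1}(c)w_k(b)$ to move the torus factors to the left. This leaves
\[
\prod_k(d_k(a),b_k)\cdot e_r(\det a)\,w_{r-1}(b_{r-1})\cdots w_1(b_1).
\]
The same relation, with $w_k(b)=(b,b)e_{k+1}(b)^{-1}e_k(b)w_k$, shows by induction that
\[
w_{r-1}(b_{r-1})\cdots w_1(b_1)=\prod_k(d_k(b),b_k)\cdot e_r(\det b)^{-1}\s(b)\,w.\qedhere
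\]
\end{proof}

For genuine $f\in C_c^\infty(\tG)$ define a test function on $\tG_{r-1}$ by
\[
\PP f(g')=\int_{F^\times}\int_Uf(u\,e_r(t)\,g'\,w)\,|\det g'|^{-1/2}|t|^{(r-1)/2}\,du\,\dm t.
\]
Apply Lemma~\ref{lem:stable} in both variables to the constant term of $f$ along $U$. For large $m_0$ and $f_1=f^{(m_0)}/\operatorname{vol}(N_{m_0})^2$, it shows that $(\bar u,u)\mapsto\PP[f_1(\bar u\,\cdot\,u)]$ is compactly supported on $\tp U\times U_1$. Let $f^\flat\in C_c^\infty(\tG_{r-1})$ be its integral against $\psi(\bar u)\psi(u)$. Since $f_1^{(m)}=f^{(m)}$ for $m\ge m_0$ and $w^{-1}u_k(c)w=u_{k+1}(c)$, we have
\begin{equation}\label{eq:flatG}
(f^\flat)^{(m)}=\PP(f^{(m)})\qquad\text{for large }m.
\end{equation}

\begin{proposition}\label{prop:rowG}
If $J(f)\in L^1(T)$, then $J(f^\flat)=Q\,J(f)$.
\end{proposition}

\begin{proof}
Fix $\eta\in C_c^\infty(T_{r-1})$ and put $\Lambda(f)=\int\eta(b)\delta(b)^{1/2}\PP f(\s(b))\,\dm b$. By \eqref{eq:flatG},
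\[
\int\eta\,J(f^\flat)=\lim_m\Lambda(f^{(m)}).
\]
The $k$-th leading minor of $u\,e_r(t)\s(b)w$ is $\pm t\,u_{kr}\,d_{k-1}(b)$ for $k<r$. We may thus use $a$ in place of $(u,t)$ as variable of integration. By Lemma~\ref{lem:fusion},
\begin{equation}\label{eq:Lambda}
\Lambda(f)=\iint\eta(b)\operatorname{sgn}(a,b)\,\delta(a)^{1/2}f(g(a,b))\,\dm a\,\dm b.
\end{equation}
Suppose first that $f$ is supported in the big cell. Then $a$ stays in a compact set, and for large $m$ we have $\delta(a)^{1/2}f^{(m)}(g(a,b))=\prod\psi(a_{k+1}/b_k-b_k/a_k)\,J(a,f)$. This proves the result in that case.

In general choose $T_0=(1+\pp^j)^r$ so small that $f$ and $\eta$ are invariant under the corresponding right translations. Then $\Lambda$ is invariant under right translation by $T_0$. So in $\Lambda(f^{(m)})$ we may replace $\psi(n)$ by its average over conjugation by $T_0$. This average vanishes unless all $n_{k,k+1}\in\pp^{-j}$.

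We claim that the resulting integral over $(a,b,\bar n,n)$ converges absolutely, even with $m=\infty$. Write $\bar n\,g(a,b)\,n=\bar n'\s(a)n'$. The support condition says $b_k/a_k\in n'_{k,k+1}+\pp^{-j}$. For fixed $a$ and $n'$, the set of such $b$ in the support of $\eta$ has measure at most a constant times
\[
\prod_{k<r}\min(1,|a_k|)\le\min_{k<r}|d_k(a)|\le\prod_{k<r}|d_k(a)|^{1/(r-1)}.
\]
Hence the integral is bounded by $C\int_G|f|\prod_{k<r}|d_k|^{-1+1/(r-1)}dg$. This is finite by the absolute convergence of the standard intertwining integral.

Now let $f_i$ be the restriction of $f$ to the set where all $|d_k|\ge q^{-i}$. It is right $T_0$-invariant and, for large $i$, is a test function in the big cell. Our bound shows that $\int\eta J(f_i^\flat)\to\int\eta J(f^\flat)$. Also $J(f_i)\to J(f)$ in $L^1$. The proposition follows.
\end{proof}

\section{Intertwining integrals and R-matrices}\label{sec:R}

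For $k<l$ the operators $\rho_{kl}(c)=\gamma(c)\,\rr(h_{kl}(c))$ form a unitary representation of $F^\times$. Define the \emph{R-matrix}
\[
R_{kl}=\int_{F^\times}\psi(c)\,|c|^{1/2}\rho_{kl}(c)\,\dm c.
\]
On a given element of $\E$, the shells with $|c|$ large contribute zero and the rest converges absolutely. Under the Mellin transform $R_{kl}$ is a Tate gamma factor at $1/2$, which has absolute value one. So it preserves the inner product. It commutes with left translations, with the $z_k$, and with multiplication by functions of the determinant. Put
\[
\Gamma=R_{12}\,(R_{13}R_{23})\cdots(R_{1r}R_{2r}\cdots R_{r-1,r}).
\]

The Fourier transform acts on Radon transforms as one row of R-matrices.

\begin{proposition}\label{prop:train}
For $\tau\in\tT_{r-1}$ we have
\[
\A\PP\Phi(\tau)=\int_{F^\times}(R_{1r}\cdots R_{r-1,r}\,\A\Phi)(e_r(y)\tau)\,\dm y.
\]
\end{proposition}

\begin{proof}
The function $\hat\Psi(0\oplus\cdot)$ is the Fourier transform of the pushforward of $\Psi$ to the lower right block. Apply Lemma~\ref{lem:gauss} to this pushforward, with $\varepsilon=0$ and the basis reversed. For $t'\in T_{r-1}$ and $c_k=t_k/t'_k$, we obtain
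\[
\A\PP\Phi(\s(t'))=\int_T\A\Phi(\s(t))\,S(t,t')\prod_{k<r}\psi(c_k)|c_k|^{1/2}\,\dm t,
\]
where
\[
S(t,t')=\frac{\omega(t')\,\epsilon(t')\,\gamma(t')^{1-r}}{\omega(t)}\prod_{k<l<r}\gamma(t_kt'_l).
\]
Expand each $\gamma(t_kt_l')$. Every $\gamma(t_k)$ and $\gamma(t_k')$ with $k<r$ then occurs to the power $-1$. Their product is $\gamma(c_k)^{-1}(t_k,t_k')$, and collecting the Hilbert symbols gives
\[
S(t,t')=\prod_{k<r}\gamma(c_k)\,(c_k,-t'_k\cdots t'_{r-1}).
\]
On the other hand, with $y=t_rc_1\cdots c_{r-1}$, the commutation relations give
\[
e_r(y)\,\s(t')\,h_{1r}(c_1)\cdots h_{r-1,r}(c_{r-1})=\prod_{k<r}(c_k,-t'_k\cdots t'_{r-1})\cdot\s(t).
\]
Changing variables from $t$ to $(c,y)$ proves the formula.
\end{proof}

For $x,y\in\tG$ let $\KK_f(x,y)\in\E$ be the Satake transform of $g\mapsto f(xgy)$. Then
\begin{equation}\label{eq:Kequiv}
\KK_f(x\tau'u',\,u\tau y)=\delta(\tau')^{-1/2}\delta(\tau)^{1/2}\,\lt(\tau')\rr(\tau)\,\KK_f(x,y)\qquad(u,u'\in N).
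\end{equation}
By Lemma~\ref{lem:stable} the following elements of $\E$ do not depend on large $m$:
\[
Z(\Phi)=\Gamma\A\Phi^{(m)},\qquad Z(f)=\KK_{f^{(m)}}(1,w_0).
\]
They collect the Bessel distributions of all principal series. We show that both are the partition function of the model.

\begin{theorem}\label{thm:Z}
Suppose that $\Phi$ matches $f$, and put $\Omega=I(\Phi)=J(f)$. Let $\chi_1,\dots,\chi_r\in C_c^\infty(F^\times)$, regarded also as functions of the determinant. If $Z$ is either $Z(\Phi)$ or $Z(f)$, then
\[
\int_TZ(\s(t))\prod_{k=1}^r\chi_k(t_1\cdots t_k)\,\dm t=\int_{F^\times}\chi_1\,Q\,\chi_2\,Q\cdots Q\,\chi_r\,\Omega\ \dm a.
\]
In particular $Z(\Phi)=Z(f)$.
\end{theorem}

\begin{proof}
For $r=1$ we have $Z=\Omega$. All of $I$, $J$ and $Z$ commute with multiplication by functions of the determinant, so we may absorb $\chi_r$ into $\Phi$ and $f$. By Lemma~\ref{lem:L1} and Propositions~\ref{prop:rowX} and~\ref{prop:rowG}, the test functions $\chi_{r-1}\Phi^\flat$ and $\chi_{r-1}f^\flat$ match. Their common Kloosterman integral is $\chi_{r-1}Q\Omega$.

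By \eqref{eq:flatX} and Proposition~\ref{prop:train},
\[
Z(\chi_{r-1}\Phi^\flat)(\tau)=\chi_{r-1}(\det\tau)\int_{F^\times}Z(\Phi)(e_r(y)\tau)\,\dm y.
\]
The same formula holds for $f$, by \eqref{eq:flatG} and integration over $N$ in stages. The theorem follows by induction.
\end{proof}

\section{Spherical partition functions}\label{sec:spherical}

Put
\[
D=\prod_{k<l}(1-q^{-1}z_k/z_l),\qquad \bar D=\prod_{k<l}(1-q^{-1}z_l/z_k).
\]
Both are invertible on $\E$. If $\Phi$ is $K$-invariant, then $g\mapsto\A(g\Phi)$ is a spherical vector with inducing data \eqref{eq:Aequiv}. The Casselman--Shalika formula \cite{CS} at the identity gives $\A\Phi^{(m)}=D\A\Phi$ for large $m$, that is,
\begin{equation}\label{eq:ZX}
Z(\Phi)=\Gamma D\,\A\Phi.
\end{equation}

On the cover we get two Whittaker functions. Let $H\in\E$ have compact support. If $H$ is right $T(\oo)$-invariant put $\phi_H(u\tau k)=\delta(\tau)^{1/2}H(\tau)$. If it is left $T(\oo)$-invariant put $\phi'_H(k\tau u)=\delta(\tau)^{-1/2}H(\tau)$. For $g\in\tG$ and large $m$ define
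\begin{align*}
\W_gH(\tau)&=\delta(\tau)^{-1/2}\int_{N_m^-}\phi_H(\tau\bar ng)\,\psi(\bar n)^{-1}d\bar n,\\
\W'_gH(\tau)&=\delta(\tau)^{1/2}\int_{N_m^-}\phi'_H(g\bar n\tau)\,\psi(\bar n)\,d\bar n.
\end{align*}
Then $\W_g$ is a finite combination of right translations and $\W'_g$ of left translations. We have $w_0u_i(c)w_0^{-1}=\bar u_{r-i}(-c)$. So \eqref{eq:Kequiv} gives
\begin{equation}\label{eq:ZG}
Z(f)=\hat\varphi\,\W'_{g_1}\W_{w_0g_2}\one\qquad\text{if }f(g)=\tilde\varphi(g_1gg_2).
\end{equation}

We analyze these operators one simple root at a time. Write $\rho_i=\rho_{i,i+1}$, $R_i=R_{i,i+1}$ and $Y_i=\rho_i(\varpi)$, so that $Y_i^2=z_i/z_{i+1}$. For nonzero $\kappa\in\oo$ put
\[
p_\kappa(Y)=1+\sum_{k\ge1}Y^k\int_{v(c)=-k}\gamma(c)^{-1}\psi(\kappa c)\,\dm c,\qquad l_\kappa(Y)=\frac{p_\kappa(Y)}{1-q^{-1}Y^2}.
\]
The Gauss sum $\int_{v(c)=-1}\gamma(c)^{-1}\psi(c)\,\dm c$ equals $q^{-1/2}$. Evaluating the shells, we find
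\begin{equation}\label{eq:l}
\begin{aligned}
l_\kappa(Y)&=\sum_{i=0}^jY^{2i}&&\text{if }v(\kappa)=2j+1,\\
(1-eq^{-1/2}Y)\,l_\kappa(Y)&=\sum_{i=0}^jY^{2i}-eq^{-1/2}\sum_{i=0}^{j-1}Y^{2i+1}&&\text{if }v(\kappa)=2j,\ e=(\varpi,\kappa).
\end{aligned}
\end{equation}
Both right sides are palindromic of degree $2j$. For a unit $c$ we have $p_{c\kappa}(Y)=p_\kappa((\varpi,c)Y)$.

\begin{lemma}\label{lem:rankone}
Fix $i$ and $g$.
\begin{enumerate}
\item $\W_g$ is a finite linear combination of operators $\rr(\tau)p_\kappa(Y_i)$ with $\kappa=\alpha_i(\tau)^{-1}\in\oo$.
\item $\W'_g\one$ is a finite linear combination of functions $\lt(\tau')\,p_{-\kappa'\Delta}(Y_i^{-1})\one$ with $\kappa'=\alpha_i(\tau')\in\oo$. Here $\Delta$ is the function $t_it_{i+1}$, which commutes with $Y_i$ and is a unit on the support of $\one$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $H=\one$, whose left translates span the domain of $\W_g$. Let $\phi$ be the average of $\phi_H(\,\cdot\,g)$ over $N_m^-$. By Lemma~\ref{lem:stable}, $\W_gH$ is $\delta^{-1/2}$ times a multiple of $\int_F\phi(\,\cdot\,\bar u_i(c))\psi(-c)\,dc$.

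The function $\phi$ is a finite combination of right translates of $\phi_H$. By the Iwasawa decomposition, each translating element is $u\,\bar u_i(c')\,\tau k$, with $u$ in the unipotent radical of the minimal standard parabolic subgroup for $\alpha_i$. Moving $\tau$ past $\bar u_i(c)$, we are reduced to $\rr(\tau)$ applied to
\[
\delta^{-1/2}\int_F\phi_H(\,\cdot\,\bar u_i(c))\,\psi(-\kappa c)\,dc.
\]
This vanishes unless $\kappa\in\oo$. For $|y|<1$ we have $\bar u_i(-1/y)=u_i(-y)w_i(y)u_i(-y)\in Nh_i(y)K$. Also $\rr(h_i(y))H=\gamma(y)^{-1}Y_i^{v(y)}H$. So the integral is $p_\kappa(Y_i)H$, which proves (1).

For (2) we argue on the left. Now $\bar u_i(-1/y)\in Kh_i(1/y)N$, and the rank one integral is
\[
\one+\int_{|c|>1}\psi(-\kappa'c)\,\lt(h_i(c))\one\,\dm c.
\]
By \eqref{eq:conj}, $\lt(h_i(c))\one=(c,\Delta)\gamma(c)^{-1}Y_i^{v(c)}\one$. The substitution $c\mapsto\Delta c$ finishes the proof.
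\end{proof}

Let $\sigma_iH(\tau)=H(w_i\tau w_i^{-1})$, so that $\sigma_i\rr(\tau)\sigma_i^{-1}=\rr(w_i^{-1}\tau w_i)$. Put
\[
\sigma_0=\sigma_1(\sigma_2\sigma_1)\cdots(\sigma_{r-1}\cdots\sigma_1),\qquad \overline\W_g=\sigma_0\W_g\sigma_0^{-1}.
\]

\begin{proposition}\label{prop:exchange}
On right $T(\oo)$-invariant functions we have $R_i\sigma_i\,D^{-1}\W_g=D^{-1}\W_g\,\sigma_i$ for every $i$. Consequently $\Gamma\,\bar D^{-1}\overline\W_g=D^{-1}\W_g$.
\end{proposition}

\begin{proof}
The factors of $D$ other than $1-q^{-1}Y_i^2$ are permuted by $\sigma_i$. By Lemma~\ref{lem:rankone} it is enough to treat $\rr(\tau)l_\kappa(Y_i)$ in place of $D^{-1}\W_g$. By \eqref{eq:conj}, conjugation by $\sigma_i$ sends $Y_i$ to $Y_i^{-1}$ and $\rr(\tau)$ to $\gamma(\kappa)\rr(\tau)\rho_i(\kappa)$. Moving $R_i$ past $\rr(\tau)$ inserts $(c,\kappa)$ into its defining integral. So we must check that
\[
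\gamma(\kappa)\,R^\kappa(Y)\,Y^{v(\kappa)}l_\kappa(Y^{-1})=l_\kappa(Y),\qquad R^\kappa(Y)=\int\psi(c)(c,\kappa)|c|^{1/2}Y^{v(c)}\,\dm c.
\]
If $v(\kappa)$ is odd, then $R^\kappa=\gamma(\kappa)^{-1}Y^{-1}$. If it is even, then $R^\kappa=(1-eq^{-1/2}Y^{-1})/(1-eq^{-1/2}Y)$. In both cases the identity is the palindromic property in \eqref{eq:l}.

Now multiply the operators $R_i\sigma_i$ along the word defining $\sigma_0$, and move the $\sigma_i$ to the right. The factor $R_j$ in the block $(l-1,\dots,1)$ gets conjugated by all the preceding $\sigma$'s. Under this conjugation $e_{j+1}(c)$ goes to $e_l(c)$ and $e_j(c)$ to $e_{l-j}(c)$, each acquiring the sign $(c,-1)^{l-1-j}$. The signs cancel and $R_j$ becomes $R_{l-j,l}$. So the product is $\Gamma\sigma_0$, which proves the second assertion.
\end{proof}

\begin{remark}
The first assertion is a form of the functional equation of Kazhdan and Patterson \cite{KP}. Their scattering matrix was identified with the R-matrix of a quantum group in \cite{BBB}, which explains our terminology. Since we work with one reduced word, we do not have to invoke the Yang--Baxter equation.
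\end{remark}

Define
\begin{equation}\label{eq:E}
E_{g_1,g_2}=\W'_{g_1}\,\bar D^{-1}\,\overline\W_{w_0g_2}\,\one.
\end{equation}
By Proposition~\ref{prop:exchange}, equation \eqref{eq:ZG} becomes
\begin{equation}\label{eq:ZG2}
Z(f)=\hat\varphi\,\Gamma D\,E_{g_1,g_2}.
\end{equation}
In view of \eqref{eq:ZX}, we must show that $E_{g_1,g_2}$ is a Radon transform. We will characterize Radon transforms by one condition for each simple reflection.

For $\Delta\in F^\times$ let $\V_\Delta$ be the space of functions
\[
\theta(y)=|y|^{1/2}\int_F\Phi\begin{pmatrix}\Delta/y+yu^2&yu\\yu&y\end{pmatrix}du\qquad(y\in F^\times),
\]
where $\Phi\in C_c^\infty(X_2)$ is $\GL_2(\oo)$-invariant. Scaling $\Phi$ and using \eqref{eq:hecke}, we see that
\begin{equation}\label{eq:V}
\theta\in\V_\Delta\quad\Longrightarrow\quad\theta(cy)\in\V_{\Delta/c^2}\quad\text{and}\quad\theta(\varpi y)+\theta(y/\varpi)\in\V_\Delta.
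\end{equation}
For $\nu,\nu'\in\mathbb Z^r$ write $\nu\succeq\nu'$ if $\nu_1+\dots+\nu_k\ge\nu'_1+\dots+\nu'_k$ for all $k$, with equality for $k=r$. Call $\nu$ \emph{increasing} if $\nu_1\le\dots\le\nu_r$. Only finitely many increasing $\nu$ satisfy $\nu\succeq\nu'$ for a given $\nu'$.

\begin{definition}
The \emph{$i$-th slice} of $H\in\E$ at $t\in T$ is the function $y\mapsto(\rho_i(y/t_i)H)(\s(t))$. We call $H$ \emph{admissible} if
\begin{enumerate}
\item it is $T(\oo)^2$-invariant;
\item the valuations $v(t)$ on its support lie in a finite union of sets $\{\nu:\nu\succeq\nu'\}$;
\item for all $i$ and $t$, its $i$-th slice at $t$ lies in $\V_{t_it_{i+1}}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:admissible}
The Radon transform is a bijection from $K$-invariant functions in $C_c^\infty(X)$ onto admissible functions.
\end{proposition}

\begin{proof}
We begin with the ground state. Suppose that $\Phi$ is $K$-invariant and supported on matrices with elementary divisors $\varpi^\nu$, with $\nu$ increasing. The lower right $k\times k$ minor of $nt^*\tp n$ is $t_1\cdots t_k$, so $\A\Phi$ is supported where $v(t)\succeq\nu$. If $v(t)=\nu$, then $t_1$ divides all entries of $nt^*\tp n$, so the last column of $n$ is integral. By induction $n\in N(\oo)$. Thus
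\begin{equation}\label{eq:ground}
\A\Phi(\s(t))=\omega(t)\,\delta(t)^{1/4}\,\Phi(t)\qquad\text{if }v(t)=\nu.
\end{equation}
Every $K$-orbit contains a diagonal matrix, so $\A$ is injective.

For $r=2$ this triangularity has the following consequence. Let $\theta\in\V_\Delta$ be nonzero and let $k$ be the least valuation on its support. Then $2k\le v(\Delta)$. If equality holds, $\theta$ is constant on $\varpi^k\oo^\times$, because unimodular binary forms are classified by their discriminants.

Write $H(\s(t))=\omega(t)H^\circ(t)$ and $\Delta=t_it_{i+1}$. If $t'$ is $t$ with $(t_i,t_{i+1})$ replaced by $(ct_i,t_{i+1}/c)$, then $\s(t)h_i(c)=(c,ct_i)\s(t')$. It follows that the $i$-th slice of $H$ is a nonzero constant times
\begin{equation}\label{eq:slice}
\bigl(\gamma(y)\gamma(\Delta/y)\bigr)^{r-i-1}H^\circ(t_1,\dots,y,\Delta/y,\dots,t_r).
\end{equation}
Take $H=\A\Phi$, and integrate first over the unipotent radical of the parabolic subgroup with a $2\times2$ block in the relevant position. This gives a $\GL_2(\oo)$-invariant function on $X_2$, compactly supported on each compact set of determinants. The first factor in \eqref{eq:slice} is an invariant of the binary form. So the slice lies in $\V_\Delta$, and $\A\Phi$ is admissible.

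Conversely let $H\neq0$ be admissible, and let $\nu$ be minimal for $\succeq$ among the valuations on its support. Take $t$ in the support with $v(t)=\nu$. Then $\nu_i$ is the least valuation on the support of the $i$-th slice at $t$. Hence $\nu$ is increasing. If $\nu_i=\nu_{i+1}$, then by \eqref{eq:slice} the value $H^\circ(t)$ is unchanged when $(t_i,t_{i+1})$ is replaced by $(ct_i,t_{i+1}/c)$ with $c$ a unit.

So on $\varpi^\nu T(\oo)$ the function $H^\circ$ depends only on the discriminants of the Jordan blocks, that is, on the $K$-orbit. By \eqref{eq:ground} we can remove $\nu$ from the support by subtracting a Radon transform supported on valuations $\succeq\nu$. Only finitely many increasing $\nu$ can occur, so the process ends with zero.
\end{proof}

The next lemma is the rank one identity on which everything rests. It is a local form of the genus character formula used in \cite{Koh}. We write $[Y^k]$ for the coefficient of $Y^k$ in a power series.

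\begin{lemma}\label{lem:genus}
For nonzero $\kappa_1,\kappa_2\in\oo$, the function
\[
\theta(y)=(y,\kappa_1)\cdot[Y^{v(y)}]\bigl(l_{\kappa_1}(Y)\,p_{\kappa_2}(Y)\bigr)
\]
lies in $\V_{-\kappa_1\kappa_2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:l}, multiplying $\kappa_1$ of valuation $0$ or $1$ by $\varpi^{2j}$ multiplies $l_{\kappa_1}$ by $Y^j$ times a polynomial in $Y+Y^{-1}$. By \eqref{eq:V} we may therefore assume $v(\kappa_1)\le1$. We take $\Phi$ supported on integral matrices with determinant in $-\kappa_1\kappa_2\oo^{\times2}$. Then both sides vanish for $y\notin\oo$. Let $k=v(y)\ge0$.

If $\kappa_1$ is a unit, let $\Phi=1$ on this set. With $x=yu$, the integral over $u$ is
\[
q^k\int_\oo1_{\pp^k}(x^2-\kappa_1\kappa_2)\,dx=\int_{\pp^{-k}}\int_\oo\psi\bigl(c(\kappa_1\kappa_2-x^2)\bigr)\,dx\,dc=\sum_{j=0}^kq^{j/2}\,[Y^j]\,p_{\kappa_1\kappa_2}.
\]
Multiplying by $q^{-k/2}$ gives the coefficient of $Y^k$ in $p_{\kappa_1\kappa_2}(Y)/(1-q^{-1/2}Y)$. This series is $l_{\kappa_1}(eY)p_{\kappa_2}(eY)$ with $e=(\varpi,\kappa_1)$, as required.

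If $v(\kappa_1)=1$, our matrices have rank at most one modulo $\pp$. Let $\chi(c)=(c,\kappa_1)$ for units $c$, and $\chi(c)=0$ otherwise. Let $\Phi$ be $\chi$ of any unit represented by the form, and $0$ if there is none. For $k=0$ the integral is $\chi(y)$, as required.

For $k\ge1$ the integral is $q^k\int_\oo\chi((x^2-\kappa_1\kappa_2)/y)\,dx$. For all $b\in F$ we have
\[
\chi(b)=\gamma(\kappa_1)\,q^{1/2}\int_{v(c)=-1}(c,\kappa_1)\psi(cb)\,\dm c.
\]
Insert this and integrate over $x$. The result is
\[
q^{k/2}\gamma(\kappa_1)\int_{v(c)=-1}(c,\kappa_1)\,\gamma(cy)\,\psi(-c\kappa_1\kappa_2/y)\,\dm c.
\]
Put $c'=-c\kappa_1/y$. Then $(c,\kappa_1)=(c'y,\kappa_1)$ and $\gamma(cy)=\gamma(c')^{-1}\gamma(\kappa_1)^{-1}(c',\kappa_1)$. We get $q^{k/2}(y,\kappa_1)[Y^k]p_{\kappa_2}$. Since $l_{\kappa_1}=1$, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:E}
The function $E_{g_1,g_2}$ is admissible.
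\end{proposition}

\begin{proof}
Condition (1) is clear. Condition (2) holds because $\W'$ and $\overline\W$ are finite sums and $z_l/z_k$ raises the support for $k<l$.

Fix $i$. Counting signs as in Proposition~\ref{prop:exchange}, conjugation by $\sigma_0$ sends $h_{r-i}(c)$ to $h_i(1/c)$, and so $Y_{r-i}$ to $Y_i^{-1}$. By Lemma~\ref{lem:rankone}, $E_{g_1,g_2}$ is a finite combination of functions $D'\,\lt(\tau')\rr(\tau)H$. Here $D'=(1-q^{-1}Y_i^{-2})\bar D^{-1}$ and
\[
H=l_\kappa(Y_i^{-1})\,p_{-\kappa'\Delta}(Y_i^{-1})\,\one,\qquad \kappa=\alpha_i(\tau)\in\oo,\quad\kappa'=\alpha_i(\tau')\in\oo.
\]

Group the terms of the series $D'$ by their effect on the valuations $v(t_1\cdots t_k)$ with $k\ne i$. Only finitely many groups contribute to a given slice, and each is a Laurent polynomial symmetric in $z_i$ and $z_{i+1}$. By \eqref{eq:V}, such polynomials preserve condition (3) for $i$. So we may omit $D'$.

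Fix $t$ and let $\Delta_0$ be the value of $\Delta$ at $\tau'\s(t)\tau$. The slice of $\lt(\tau')\rr(\tau)H$ at $t$ vanishes unless $\Delta_0$ is a unit. By \eqref{eq:conj} it equals
\[
y\mapsto(y/t_i,\kappa)\,\bigl(\rho_i(y/t_i)H\bigr)(\tau'\s(t)\tau).
\]
Let $\tau_i$ and $\tau_i'$ be the $i$-th coordinates of $\tau$ and $\tau'$. If $H$ is replaced by $Y_i^{-k}\one$, the second factor becomes the characteristic function of $v(\tau_i\tau_i'y)=k$, times a constant independent of $k$. Hence the slice is a multiple of $\theta(\tau_i\tau'_iy)$, where $\theta$ is the function of Lemma~\ref{lem:genus} with $\kappa_1=\kappa$ and $\kappa_2=-\kappa'\Delta_0$. Finally
\[
-\kappa_1\kappa_2=\kappa\kappa'\Delta_0=(\tau_i\tau'_i)^2\,t_it_{i+1}.
\]
By \eqref{eq:V} the slice lies in $\V_{t_it_{i+1}}$.
\end{proof}

We may now \emph{define} $\Phi_{g_1,g_2}$ to be the $K$-invariant function with $\A\Phi_{g_1,g_2}=E_{g_1,g_2}$.

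\begin{proposition}\label{prop:span}
We have $\Phi_{1,1}=\Phi_0$. The functions $(\det x,\varpi)^\varepsilon\Phi_{g_1,g_2}$, with $\varepsilon\in\{0,1\}$, span the $K$-invariant functions in $C_c^\infty(X)$.
\end{proposition}

\begin{proof}
Let $\lambda$ and $\lambda'$ be weakly decreasing, and take $g_1=\s(\varpi^{\lambda'})$ and $w_0g_2=\s((\varpi^\lambda)^*)$. In the integrals defining $\W'_{g_1}$ and $\W_{w_0g_2}$, conjugate $\bar n$ past these torus elements. The resulting characters are trivial on $N^-(\oo)$.

Let $\bar n\in N^-$. If $\bar n\in N\tau K$ then $v(\tau)\succeq0$, and if $\bar n\in K\tau N$ then $0\succeq v(\tau)$. In both cases equality holds only for $\bar n\in N^-(\oo)$. Hence $E_{g_1,g_2}$ is supported on valuations $\succeq\nu=-\lambda-\lambda'$. Its restriction to valuation $\nu$ is a nonzero multiple of
\begin{equation}\label{eq:lead}
\tau\mapsto\one\bigl(\s(\varpi^{\lambda'})\,\tau\,\s(\varpi^\lambda)\bigr).
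\end{equation}

For $\lambda=\lambda'=0$ the multiple is $1$, and this function $E_{g_1,g_2}$ is $E_{1,1}$ because $w_0\in K$. By \eqref{eq:ground}, the admissible function $E_{1,1}-\A\Phi_0$ vanishes at valuation $0$. There is no other increasing $\nu\succeq0$, so it is zero.

Now fix an increasing $\nu$ with $j$ distinct entries. There are $2^j$ orbits of $K$ with elementary divisors $\varpi^\nu$. At $\tau=\s(\varpi^\nu)\s(u)$ with $u\in T(\oo)$, the product of \eqref{eq:lead} with $(\det\tau,\varpi)^\varepsilon$ is a constant times
\[
\prod_i(u_i,\varpi)^{\varepsilon-\lambda_i+\sum_k\lambda_k}.
\]
Choose $\lambda$ constant where $\nu$ is constant, and dropping by $0$ or $1$ wherever $\nu$ rises. Then $\lambda'=-\nu-\lambda$ is weakly decreasing. With the choice of $\varepsilon$, this gives $2^j$ distinct characters of $T(\oo)$. So the leading terms span the $2^j$-dimensional space described by \eqref{eq:ground}. Induction on the number of increasing $\nu'\succeq\nu$ completes the proof.
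\end{proof}

\section{The fundamental lemma}\label{sec:FL}

It remains to recover Kloosterman integrals from partition functions.

\begin{proposition}\label{prop:pair}
There are constants $C,C'>0$, depending only on $F$ and $r$, with the following property. Let $\Phi$ and $f$ be test functions supported where all $d_k\ne0$. Let $\Phi'\in C_c^\infty(X)$ be $K$-invariant and let $f'(g)=\tilde\varphi(g_1gg_2)$. Then
\[
\langle I(\Phi),I(\Phi')\rangle=C\,\langle\mu Z(\Phi),Z(\Phi')\rangle,\qquad
\langle J(f),J(f')\rangle=C'\,\langle\mu Z(f),Z(f')\rangle.
\]
\end{proposition}

\begin{proof}
By the support assumption and our formulas for the invariant measures, the left sides equal $\langle\Phi^{(m)},\Phi'\rangle$ and $\langle f^{(m)},f'\rangle$ for large $m$.

Apply Lemma~\ref{lem:L1} to the $K$-average of $\Phi^{(m)}$. It gives
\[
\langle\Phi^{(m)},\Phi'\rangle=\int_K\langle\mu\A(k\Phi^{(m)}),\A(k\Phi')\rangle\,dk.
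\]
By \eqref{eq:Aequiv} the integrand is a density on $B^-\backslash G$. So, up to a positive constant, we may integrate over $N$ instead. By Lemma~\ref{lem:stable}, $\A(n\Phi^{(m)})$ is $\psi(n)^{-2}\A\Phi^{(m)}$ for $n\in N_m$ and is zero for other $n\in N$. The integral is thus $\langle\mu\A\Phi^{(m)},\A\Phi'^{(m)}\rangle$. Since $\Gamma$ preserves inner products and commutes with $\mu$, the first formula follows.

For the second, let $f_1$ be any genuine test function and suppose first that $f'=\tilde\varphi$. Apply \eqref{eq:planch} to the convolution of the $K\times K$-average of $f_1$ with the adjoint of $f'$. The Satake transform respects convolutions and adjoints. So $\langle f_1,f'\rangle$ is a fixed positive multiple of
\[
\int_{K\times K}\langle\mu\KK_{f_1}(k,k'),\KK_{f'}(k,k')\rangle\,dk\,dk'.
\]
By \eqref{eq:Kequiv} the integrand is a density on $G/B\times B\backslash G$. Both sides are therefore unchanged when $f_1$ and $f'$ are translated simultaneously, and the formula holds for all $g_1,g_2$. Take $f_1=f^{(m)}$ and integrate over $N^-\times w_0N$. By Lemma~\ref{lem:stable} we obtain $\langle\mu Z(f),Z(f')\rangle$, exactly as before.
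\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
Let $\Phi'=\Phi_{g_1,g_2}*\varphi$ and $f'(g)=\tilde\varphi(g_1gg_2)$. By \eqref{eq:hecke}, \eqref{eq:ZX} and \eqref{eq:ZG2},
\[
Z(\Phi')=\hat\varphi\,\Gamma D\,E_{g_1,g_2}=Z(f').
\]
Let $\Omega\in C_c^\infty(T)$. We can choose $\Phi$ and $f$ supported where all $d_k\ne0$, with $I(\Phi)=J(f)=\Omega$. Theorem~\ref{thm:Z} gives $Z(\Phi)=Z(f)$. By Proposition~\ref{prop:pair},
\[
C'\langle\Omega,I(\Phi')\rangle=C\langle\Omega,J(f')\rangle.
\]
Kloosterman integrals are locally constant on $T$, so $C'I(\Phi')=CJ(f')$.

Take $g_1=g_2=1$ and $\varphi=1_K$. Then $\Phi'=\Phi_0$ by Proposition~\ref{prop:span}, and both Kloosterman integrals equal $1$ at $a=1$. Hence $C=C'$, and $\Phi'$ matches $f'$ in general.

If a $K$-invariant function matches $0$, then its Radon transform vanishes by Theorem~\ref{thm:Z} and \eqref{eq:ZX}. It is then zero by Proposition~\ref{prop:admissible}. This gives the uniqueness of $\Phi_{g_1,g_2}$. The remaining assertions of Theorem~\ref{thmB} are Proposition~\ref{prop:span}, and Theorem~\ref{thmA} is the case $g_1=g_2=1$.
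\end{proof}

\begin{thebibliography}{99}
\bibitem{BLS} W. Banks, J. Levy and M. Sepanski, Block-compatible metaplectic cocycles, \emph{J. Reine Angew. Math.} 507 (1999).
\bibitem{BK} A. Berenstein and D. Kazhdan, Geometric and unipotent crystals II, \emph{Contemp. Math.} 433 (2007).
\bibitem{BBB} B. Brubaker, V. Buciumas and D. Bump, A Yang--Baxter equation for metaplectic ice, \emph{Commun. Number Theory Phys.} 13 (2019).
\bibitem{BBBG} B. Brubaker, V. Buciumas, D. Bump and H. P. A. Gustafsson, Colored vertex models and Iwahori Whittaker functions, arXiv:1906.04140.
\bibitem{CS} W. Casselman and J. Shalika, The unramified principal series of $p$-adic groups II, \emph{Compositio Math.} 41 (1980).
\bibitem{CO1} G. Chinta and O. Offen, Orthogonal period of a $\GL_3(\mathbb Z)$ Eisenstein series, in \emph{Representation Theory, Complex Analysis, and Integral Geometry}, Birkh\"auser, 2012.
\bibitem{CO2} G. Chinta and O. Offen, A metaplectic Casselman--Shalika formula for $\GL_r$, \emph{Amer. J. Math.} 135 (2013).
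\bibitem{Do1} V. C. Do, Le lemme fondamental m\'etaplectique de Jacquet et Mao en \'egales caract\'eristiques, \emph{Bull. Soc. Math. France} 143 (2015), 125--196.
\bibitem{Do2} V. C. Do, Transfer to characteristic zero of Jacquet--Mao's metaplectic fundamental lemma, preprint; see also Transfer factors for Jacquet--Mao's metaplectic fundamental lemma, arXiv:1511.01692.
\bibitem{Do3} V. C. Do, Jacquet--Mao's fundamental lemma, lecture slides, Institute for Mathematical Sciences, Singapore, 2019.
\bibitem{Giv} A. Givental, Stationary phase integrals, quantum Toda lattices, flag manifolds and the mirror conjecture, \emph{Amer. Math. Soc. Transl. Ser. 2} 180 (1997).
\bibitem{Hir} Y. Hironaka, Spherical functions of Hermitian and symmetric forms I, \emph{Japan. J. Math.} 14 (1988).
\bibitem{IS} T. Ishii and E. Stade, New formulas for Whittaker functions on $\GL(n,\mathbb R)$, \emph{J. Funct. Anal.} 244 (2007).
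\bibitem{J1} H. Jacquet, On the nonvanishing of some $L$-functions, \emph{Proc. Indian Acad. Sci. Math. Sci.} 97 (1987), 117--155.
\bibitem{J2} H. Jacquet, Repr\'esentations distingu\'ees pour le groupe orthogonal, \emph{C. R. Acad. Sci. Paris} 312 (1991), 957--961.
\bibitem{J3} H. Jacquet, Kloosterman identities over a quadratic extension, \emph{Ann. of Math.} 160 (2004); II, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).
\bibitem{KP} D. Kazhdan and S. J. Patterson, Metaplectic forms, \emph{Publ. Math. IH\'ES} 59 (1984).
\bibitem{Koh} W. Kohnen, Fourier coefficients of modular forms of half-integral weight, \emph{Math. Ann.} 271 (1985).
\bibitem{LM} E. Lapid and Z. Mao, A conjecture on Whittaker--Fourier coefficients of cusp forms, \emph{J. Number Theory} 146 (2015).
\bibitem{Mac} I. G. Macdonald, \emph{Spherical Functions on a Group of $p$-adic Type}, Ramanujan Institute, Madras, 1971.
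\bibitem{Mao} Z. Mao, A fundamental lemma for metaplectic correspondence, \emph{J. Reine Angew. Math.} 496 (1998).
\bibitem{MW} Z. Mao and C. Wan, A local Fourier-transform proof of Offen's spherical transfer theorem, arXiv:2610.40819.
\bibitem{Off1} O. Offen, Kloosterman--Fourier inversion for symmetric matrices, \emph{Bull. Soc. Math. France} 133 (2005).
\bibitem{Off2} O. Offen, Stable relative Bessel distributions on $\GL(n)$ over a quadratic extension, \emph{Amer. J. Math.} 129 (2007).
\bibitem{PP} M. Patnaik and A. Pusk\'as, On Iwahori--Whittaker functions for metaplectic groups, arXiv:1509.01594.
\bibitem{SV} Y. Sakellaridis and A. Venkatesh, Periods and harmonic analysis on spherical varieties, \emph{Ast\'erisque} 396 (2017).
\bibitem{Sato} F. Sato, On functional equations of zeta distributions, \emph{Adv. Stud. Pure Math.} 15 (1989).
\bibitem{Sav} G. Savin, Local Shimura correspondence, \emph{Math. Ann.} 280 (1988).
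\bibitem{Sta} E. Stade, On explicit integral formulas for $\GL(n,\mathbb R)$-Whittaker functions, \emph{Duke Math. J.} 60 (1990).
\end{thebibliography}
\end{document}
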